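\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\Fa}{F^{\mathrm{a}}}
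\newcommand{\agv}{\Gamma_{\mathrm{ari},v}}
\newcommand{\un}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[$v$-adic gamma values over global function fields]{Frobenius products and $v$-adic gamma values over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field and $v$ any place of $k$. We determine all algebraic relations among the values of the $v$-adic arithmetic, geometric and two-variable gamma functions of $k$, where the geometric argument lies in $k$ and the arithmetic argument is an arbitrary $p$-adic integer. This extends a theorem of Chang, Wei and Yu on the arithmetic gamma function of $\FF_q(\theta)$ at rational arguments. Already for the arithmetic gamma function, the answer depends on the ideal class of $v$. The proof rests on a general theorem: infinite products along the Frobenius of a curve, with arbitrary $p$-adic exponents, satisfy only monomial relations.
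\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
According to a conjecture of Rohrlich and Lang, the translation, reflection and multiplication formulas should be the only source of algebraic relations among the values of Euler's gamma function at rational numbers. For Morita's $p$-adic gamma function one has to add the Gross--Koblitz formula. Over a global function field $k$, Goss and Thakur constructed arithmetic, geometric and two-variable gamma functions (see \cite{T91} and \cite[Chapter 9]{Go96}), and the same problem can be posed at every place.

For $k=\FF_q(\theta)$, the infinite place and rational arguments, it was solved by Anderson--Brownawell--Papanikolas \cite{ABP04}, Chang--Papanikolas--Thakur--Yu \cite{CPTY10} and Wei \cite{Wei22}. At a finite place $v$ of $\FF_q(\theta)$, Chang, Wei and Yu \cite{CWY} expressed arithmetic gamma values through crystalline--de~Rham periods of Carlitz motives and proved
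\begin{equation}\label{eq:CWY}
\trdeg_{\bar k}\bar k\big(\agv(y)\ \big|\ (q^\ell-1)y\in\ZZ\big)=\ell-\gcd(\ell,\deg v).
\end{equation}
The loss of $\gcd(\ell,\deg v)$ is caused by Thakur's Gross--Koblitz formula \cite{T88}. Adam \cite{Ad23} obtained the case $\deg v\mid\ell$ by Mahler's method. Since then, T.-W.~Chang has proved Gross--Koblitz formulas for the other two gamma functions \cite{Ch25} and has compared the $\infty$-adic and $v$-adic algebras of arithmetic gamma values \cite{Ch26}. Wei \cite{Wei26} has established a further $v$-adic Chowla--Selberg formula and has formulated a $v$-adic Lang--Rohrlich conjecture for geometric gamma values. At irrational arguments, the published results known to us concern the transcendence of a single value over $\FF_q(\theta)$; see Mend\`es France--Yao \cite{MY97}, Wen--Yao \cite{WY02} and \cite{Ad23}.

Formula \eqref{eq:CWY} is subject to three restrictions: the field is rational, the arguments are rational, and only one of the three gamma functions occurs. In this paper we remove all three at once.

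\subsection{Algebraic relations among \texorpdfstring{$v$}{v}-adic gamma values}\label{sec:intro-gamma}
Let $k$ be a global function field of characteristic $p$ with field of constants $\FF_q$. Let $\infty$ be a place of any degree, and $A$ the ring of functions regular away from $\infty$. The other places are called finite. Let $v$ be a place, finite or not. Denote by $A_{+,n}$ the set of monic $a\in A$ with $\ord_\infty a=-n$, and by $\un a$ the $v$-adic one-unit part of $a$ (see Section~\ref{sec:notation}). For $x\in k$, integral at $v$ if $v$ is finite, and $y=\sum y_nq^n\in\ZZ_p$ with $0\le y_n<q$, put
\begin{equation}\label{eq:def}
\Pi_v(x,y):=\prod_{n\ge0}\ \sideset{}{'}\prod_{a\in A_{+,n}}\un{x+a}^{y_n}.
\end{equation}
The prime means that $x+a$ is a unit at $v$ if $v$ is finite, and that $x+a\neq0$ if $v=\infty$. Up to nonzero algebraic factors, which play no role here, $\agv(y+1)$ is $\Pi_v(0,y)$, Goss's two-variable function is $\Pi_v(0,y)/\Pi_v(x,y)$, and Thakur's geometric function is the latter at $y=1/(1-q)$.

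We begin with the arithmetic gamma function. For finite $v$, put
\[
d_v:=\begin{cases}\deg v/\deg\infty,&\text{if the prime ideal $v$ of $A$ is principal,}\\ 1,&\text{otherwise,}\end{cases}
\]
and let $\mathcal P_v$ be the space of rational sequences $(c_n)_{n\ge0}$ with $c_{n+d_v}=c_n$ for all large $n$. Let $\mathcal P_\infty$ be the space of rational sequences which are eventually zero.

\begin{theorem}\label{thm:ari}
{\rm (See Section~\ref{sec:explicit}.)} Let $y^{(1)},\dots,y^{(r)}\in\ZZ_p$. Then
\[
\trdeg_{\bar k}\bar k\big(\agv(y^{(1)}+1),\dots,\agv(y^{(r)}+1)\big)
\]
is the rank, modulo $\mathcal P_v$, of the $q$-adic digit sequences of $y^{(1)},\dots,y^{(r)}$. In particular, for finite $v$ and $\ell\geq1$,
\[
\trdeg_{\bar k}\bar k\big(\agv(y)\ \big|\ (q^\ell-1)y\in\ZZ\big)=\ell-\gcd(\ell,d_v).
\]
\end{theorem}

So \eqref{eq:CWY} does not carry over verbatim. At a non-principal prime the transcendence degree is $\ell-1$, whatever the degree of $v$ may be.

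For the general statement, we put gamma monomials into a normal form. Finitely many values of $\Pi_v$ have a common level $U$, a compact open group of ideles. To each class $c$ in $C:=\Ad^\times/k^\times U$ we attach a factorial $G(c)\in\bar k^\times$, essentially the product of the effective divisors in $c$. By splitting residue classes and rescaling them by $k^\times$, which are the operations behind the multiplication formula, any monomial in the given values is turned explicitly into an algebraic multiple of
\[
\un{\fd}\cdot\Pi(m),\qquad \Pi(m):=\prod_{c\in C}G(c)^{m(c)}.
\]
Here $m:C\to\QQ$ takes finitely many values, $\fd\in\Div(k)\otimes\QQ_p$, and $\un\fd$ is a finite product of $p$-adic powers of algebraic elements (see Section~\ref{sec:normal}).

For finite $v$, call $m$ \emph{standard} if it agrees, on all classes of large degree, with the sum of a $k_\infty^\times$-invariant function and a $k_v^\times$-invariant function. The first summand corresponds to reflection formulas, and the second to Gross--Koblitz formulas. For $v=\infty$, call $m$ \emph{standard} if it agrees in large degree with a $k_\infty^\times$-invariant function whose sum over the finite group $C/k_\infty^\times$ is zero. Let $\pi_v\in k$ be the uniformizer used to define one-unit parts.

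\begin{theorem}\label{thm:main}
{\rm (See Section~\ref{sec:proof-main}.)}
\begin{enumerate}
\item The transcendence degree over $\bar k$ of any finite set of values $\Pi_v(x,y)$ is the rank of the group that they generate in $\CC_v^\times/\bar k^\times$. Thus all their algebraic relations follow from monomial relations.
\item The product $\un\fd\,\Pi(m)$ is algebraic over $k$ if and only if $m$ is standard and
\begin{equation}\label{eq:rational}
\fd\in\Div(k)\otimes\QQ+\QQ_p\cdot\infty+\QQ_p\cdot\dv\pi_v .
\end{equation}
\end{enumerate}
\end{theorem}

Even over $\FF_q(\theta)$, this gives an extension of \eqref{eq:CWY}, which is the case $\fn=1$ of the next statement.

\begin{corollary}\label{cor:level}
{\rm (See Section~\ref{sec:explicit}.)} Let $A=\FF_q[\theta]$ with its usual monic polynomials, let $v$ be a monic prime, and let $\fn\in A$ be monic and prime to $v$. The transcendence degree of
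\[
\bar k\big(\Pi_v(x,y)\ \big|\ \fn x\in A,\ (q^\ell-1)y\in\ZZ\big)
\]
over $\bar k$ is the number of characters $\chi$ of $(A/\fn)^\times\times\ZZ/\ell\ZZ$ which are nontrivial on the image of $\FF_q^\times\times\ZZ/\ell\ZZ$ and satisfy $\chi(v,\deg v)\ne1$.
\end{corollary}

We make no assertion about geometric arguments $x$ outside $k$.

\subsection{Algebraic independence of Frobenius products}
Let $X$ be a curve over a finite field, $\phi$ its Frobenius endomorphism, $\xi$ its generic point and $o$ a rational point. We consider the infinite products
\[
\prod_{i}\prod_{n}f_i(\xi,\phi^n\xi)^{a_{i,n}},\qquad a_{i,n}\in\ZZ_p,
\]
in the completion at $o$, where the $f_i$ are finitely many rational functions on $X\times X$ equal to $1$ on $X\times\{o\}$. No periodicity or rationality is required of the $a_{i,n}$. Such a \emph{Frobenius product} has an exponent $e(\Delta)\in\ZZ_p$ along each irreducible correspondence $\Delta\subset X\times X$. See Definition~\ref{def:FP} for the precise notions.

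\begin{theorem}\label{thm:FP}
{\rm (See Section~\ref{sec:proof-FP}.)} Fix $(X,\phi,o)$, and let $F$ be the function field of $X$.
\begin{enumerate}
\item If Frobenius products $u_1,\dots,u_r$ are algebraically dependent over $F$, then $u_1^{n_1}\cdots u_r^{n_r}$ is algebraic over $F$ for some nonzero $(n_1,\dots,n_r)\in\ZZ^r$.
\item If a Frobenius product is algebraic over $F$, then its exponents tend to zero: for each $j$, we have $e(\Delta)\in p^j\ZZ_p$ for all but finitely many $\Delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
The periods of \cite{CWY} are the products
\[
\prod_{n\ge1,\ n\equiv i\bmod\ell}\frac{\theta-\theta^{q^n}}{\theta-\varepsilon^{q^n}},\qquad 1\le i\le\ell,
\]
where $\varepsilon$ is a root of $v$. They are Frobenius products on the projective line, with exponent $1$ along disjoint infinite families of Frobenius graphs. So Theorem~\ref{thm:FP} contains their algebraic independence.
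\end{remark}

\noindent\textit{Strategy of the proofs.} Products with aperiodic exponents do not come with a Frobenius difference system, and we do not use the motivic theory on which \cite{CWY} is based. We proceed as follows.
\begin{itemize}
\item[(1)] Class field theory factors $G(c)$ into fixed-point divisors of twisted Frobenius maps. The resulting correspondence annihilates the Jacobian, and this makes a power of each $\un\fd\Pi(m)$ a Frobenius product.
\item[(2)] The quotients $\partial^ju/u$ with $j\le J$, where $\partial^j$ is a hyperderivative, see the exponents of $u$ only modulo a fixed power of $p$. On an \'etale cover of $X$ they decompose into products, in a unipotent group, with prescribed poles.
\item[(3)] These unipotent products have algebraically independent coordinates, for arbitrary infinite sets of indices.
\item[(4)] Differential algebra then leads back from the $\partial^ju/u$ to $u$.
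\end{itemize}

\begin{remark}
Step (1) is modelled on Anderson's solitons and his adelic Stirling formula \cite{An92,An06}. The annihilation of the Jacobian is the mechanism behind the Brumer--Stark theorem for function fields \cite[Chapter V]{Ta84}. Logarithmic derivatives were applied to single gamma values in \cite{Al96,MY97}, and hyperderivatives of the Carlitz period and of special gamma values were studied in \cite{Ma21,HM24}. The use of \'etale covers in Step (2) is inspired by the sigma function of Mazur and Tate \cite{MT91}. Step (3) is in the spirit of Mahler's method, as extended to chains of functional equations in \cite{LP77} and applied to periods in \cite{De06}. Step (4) uses a classical argument of Kolchin \cite{Ko68}.
\end{remark}

\subsection{Organization of this paper}
Section~\ref{sec:gamma} sets up the gamma values and their normal form. In Section~\ref{sec:CS} we express them as Frobenius products. In Section~\ref{sec:relations} we derive Theorems~\ref{thm:ari} and~\ref{thm:main} and Corollary~\ref{cor:level}, assuming Theorem~\ref{thm:FP}. The last two sections use only Section~\ref{sec:FP} of what precedes them. Section~\ref{sec:unip} carries out Step (3), and Section~\ref{sec:hyper} completes the proof of Theorem~\ref{thm:FP}.

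\section{\texorpdfstring{$v$}{v}-adic gamma values}\label{sec:gamma}

\subsection{Notation}\label{sec:notation}
For each place $P$ of $k$, let $k_P$ be the completion and $\cO_P$ its valuation ring, and fix a uniformizer $\pi_P\in k$. Let $\Ad$ be the adele ring, and $\varpi_P$ the idele equal to $\pi_P$ at $P$ and to $1$ elsewhere. Put $\varpi:=\varpi_\infty$. An idele $b$ has divisor $\dv b=\sum\ord_P(b_P)P$ and degree $\deg b=\deg\dv b$.

Fix a set $\Sigma$ of representatives of $(\cO_\infty/\pi_\infty)^\times$ modulo $\FF_q^\times$. An element of $k_\infty^\times$ is \emph{monic} if its leading coefficient with respect to $\pi_\infty$ lies in $\Sigma$.

Let $\CC_v$ be the completion of an algebraic closure of $k_v$, and let $\FF\subset\bar k$ be the algebraic closures of $\FF_q$ and $k$ in it. We write $u\sim u'$ if $u/u'\in\bar k^\times$. The one-units of $\CC_v$ form a $\QQ_p$-vector space $\CC_v^1$. Let $\un{\cdot}:\CC_v^\times\to\CC_v^1$ be the unique homomorphism which is the identity on $\CC_v^1$ and kills $\pi_v$. It also kills $\FF^\times$. As divisor classes of degree zero are torsion, there is a unique $\QQ_p$-linear map
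\begin{equation}\label{eq:bracket}
\un{\cdot}:\Div(k)\otimes\QQ_p\longrightarrow\CC_v^1\quad\text{with}\quad\un{\dv a}=\un a,\quad\un\infty=1.
\end{equation}
The following lemma is a variant of a theorem of Mend\`es France and van der Poorten \cite{MP86}.

\begin{lemma}\label{lem:elem}
The element $\un\fd$ is algebraic over $k$ if and only if \eqref{eq:rational} holds.
\end{lemma}

\begin{proof}
Sufficiency is clear. For necessity, we may alter $\fd$ by $\QQ_p\infty+\QQ_p\dv\pi_v$ and multiply it by a positive integer. So assume that $\fd=\sum\lambda_i\dv a_i$, with $\lambda_i\in\ZZ_p$ and $a_i\in k\cap\CC_v^1$. Suppose that $\beta=\prod a_i^{\lambda_i}\in k_v$ is algebraic, and put $k'=k(\beta)$. Since $\pi_v$ is a $p$-basis of both $k'$ and $k_v$, we have $k'\cap k_v^{p^j}=k'^{\,p^j}$. Approximating the $\lambda_i$ by integers, we see that $\dv\beta$ is congruent to the pullback of $\fd$ to $k'$ modulo every $p^j$. So these divisors are equal, and $\fd$ has rational coefficients.
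\end{proof}

\subsection{Convergence of the gamma products}
A \emph{test function} is a locally constant, compactly supported function $\Phi:\Ad\to\QQ$ which vanishes at every adele $\alpha$ with $\alpha_\infty=0$ or $\alpha_v=0$. For an idele $b$ and an integer $n$, put
\[
\nu_\Phi(b):=\sum_{a\in k^\times}\Phi(ab),\qquad g_n(\Phi):=\prod_{a\in k^\times}\un a^{\Phi(a\varpi^n)}.
\]
By the Riemann--Roch theorem, there is $\mu_\Phi\in\QQ$ such that
\begin{equation}\label{eq:RR}
\nu_\Phi(b)=0\quad(\deg b\ll0),\qquad\nu_\Phi(b)=\mu_\Phi\,q^{\deg b}\quad(\deg b\gg0).
\end{equation}

\begin{lemma}\label{lem:conv}
We have $g_n(\Phi)\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is integer-valued. Given $j\geq1$, split it into finitely many test functions $\Phi_\lambda$ according to the class $\lambda$ of $\alpha_v$ in $k_v^\times/(1+\pi_v^j\cO_v)$. As $\un a=\un{(a\varpi^n)_v}$, we get
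\[
g_n(\Phi)\equiv\prod_\lambda\un\lambda^{\nu_{\Phi_\lambda}(\varpi^n)}\pmod{\pi_v^j}.
\]
By \eqref{eq:RR}, the exponents tend to zero $p$-adically.
\end{proof}

Let $\Phi_x$ be the characteristic function of the set of adeles $\alpha$ such that $\alpha_\infty$ is a monic unit, $\alpha_v$ is a unit, and $\alpha_P\in x+\cO_P$ for all finite $P$. For large $n$, the $n$-th factor in \eqref{eq:def} is $g_n(\Phi_x)^{y_n}$. Hence \eqref{eq:def} converges, and
\[
\Pi_v(x,y)\sim\prod_{n\ge0}g_n(\Phi_x)^{y_n}.
\]

\subsection{Normal form of gamma monomials}\label{sec:normal}
Fix $U=\prod_PU_P$, where $U_P$ is an open subgroup of $\cO_P^\times$ whose index $i_P$ is $1$ for almost all $P$. The degree maps $C=\Ad^\times/k^\times U$ onto $\ZZ$ with finite kernel. Define a test function $\Psi=\bigotimes\Psi_P$ by
\[
\Psi_P:=\mathbf 1_{U_P}\quad(P\in\{v,\infty\}),\qquad
\Psi_P:=\mathbf 1_{U_P}+i_P^{-1}\mathbf 1_{\pi_P\cO_P}\quad(P\notin\{v,\infty\}).
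\]
For an idele $c$, put
\[
\nu(c):=\nu_\Psi(c),\qquad\cD(c):=\sum_{a\in k^\times}\Psi(ac)\dv(ac),\qquad G(c):=\un{\cD(c)}\in\bar k^\times .
\]
These depend only on the class of $c$ in $C$. From the definitions,
\begin{equation}\label{eq:G-g}
G(b\varpi^n)=g_n\big(\Psi(b\,\cdot)\big)\cdot\un{\dv b}^{\nu(b\varpi^n)}.
\end{equation}
Thus $G(c)\to1$ as $\deg c\to\infty$, while $G(c)=1$ for $\deg c\ll0$. So $\Pi(m)=\prod_cG(c)^{m(c)}$ converges for every $m:C\to\QQ$ with finitely many values. Up to $\sim$, it depends only on the values of $m$ in large degree.

Given finitely many $x$, choose $U$ so that all the $\Phi_x$ are $U$-invariant. Then each $\Phi_x$ is a finite sum $\sum_ir_i\Psi(b_i\,\cdot)$ with $r_i\in\QQ$ and $b_i\in\Ad^\times$. This can be checked place by place, and is clear at $v$ and $\infty$. At any other place, the sum of $\Psi_P(b\,\cdot)$ over $b\in\cO_P^\times/U_P$ is $\mathbf 1_{\cO_P}$. Hence the dilates of $\Psi_P$ span a space containing all dilates of $\mathbf 1_{\cO_P}$ and of $\mathbf 1_{U_P}$, as required. By \eqref{eq:G-g} we obtain $\Pi_v(x,y)\sim\un\fd\,\Pi(m)$, where
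\begin{equation}\label{eq:normal}
m=\sum_i\sum_{n\ge0}r_i\,y_n\,\mathbf 1_{\{b_i\varpi^n\}},\qquad
\fd=-\sum_ir_i\Big(\sum_{n\ge0}y_n\,\nu(b_i\varpi^n)\Big)\dv b_i .
\end{equation}
The series in $\fd$ converge in $\QQ_p$. A normal form of a monomial is obtained by linearity.

\section{Frobenius correspondences and the product formula}\label{sec:CS}

\subsection{Frobenius products}\label{sec:FP}
Let $\FF$ be an algebraic closure of $\FF_p$. Let $X$ be a smooth connected projective curve over $\FF$ with a model over a finite field $\FF_Q$. Let $\phi:X\to X$ be the Frobenius endomorphism of this model, and $o$ a fixed point of $\phi$. Put $F:=\FF(X)$, choose a uniformizer $t\in F$ at $o$ defined over $\FF_Q$, and let $K:=\FF(\!(t)\!)$ be the completion.

The field $\cF:=\FF(X\times X)$ contains $F$ through the first projection, and is the function field of the curve $X_F$. Let $z$ be the pullback of $t$ by the second projection. Expansion at $o$ embeds $\cF$ into the field of \emph{convergent} series in $F(\!(z)\!)$, that is, those with positive radius of convergence over $K$. For a convergent series $f$ put
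\[
f^{(n)}(z):=f(z^{Q^n})\quad(n\ge0),\qquad f[n]:=f(t^{Q^n})\in K\quad(n\gg0).
\]
If $f\in\cF$, then $f^{(n)}=f\circ(1\times\phi^n)$, and $f[n]=f\circ(1,\phi^n)\in F$ for large $n$.

A \emph{kernel} is an element of $\cF\cap(1+zF[\![z]\!])$. A \emph{correspondence} is a prime divisor of $X\times X$ dominating both factors. The closed points of $X_F$ are the correspondences and the constant points $X(\FF)$. The map $1\times\phi$ permutes the correspondences. Taking the preimage multiplies by $Q$ the ratio of the inseparable degrees of the first and second projections, so every orbit is infinite.

\begin{definition}\label{def:FP}
A \emph{Frobenius product} is an expression
\[
u=u_0\prod_{i}\prod_{n\ge n_0}f_i[n]^{a_{i,n}}\in K^\times,\qquad a_{i,n}\in\ZZ_p,
\]
where the $f_i$ are finitely many kernels, $n_0$ is so large that all $f_i[n]$ are one-units in $F$, and $u_0$ is a finite product of $\ZZ_p$-powers of one-units in $F$. Its \emph{exponent} along a correspondence $\Delta$ is the finite sum
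\[
e(\Delta):=\sum_{i,n}a_{i,n}\ord_\Delta f_i^{(n)}.
\]
\end{definition}

Increasing $n_0$ changes only finitely many exponents. Up to such changes, exponents add when Frobenius products are multiplied.

\subsection{The class field curve}\label{sec:curve}
Return to Section~\ref{sec:normal}. Let $S$ be a finite set of places containing $v$, $\infty$ and all $P$ with $i_P>1$. Class field theory gives an abelian extension $F\subset\bar k$ of $k$, finite over $k\FF$ and unramified outside $S$, whose Galois group is identified by the Artin map $\rho$ with the profinite completion of $C$. We normalize $\rho(c)$ to act on $\FF$ as the $q^{\deg c}$-th power. Let $X$ be the curve over $\FF$ with function field $F$, and $o$ the point above $v$ given by $F\subset\CC_v$. We identify divisors of $k$ with their pullbacks to $X$. Since $\Jac(X)(\FF)$ is torsion, the rules \eqref{eq:bracket} define $\un\cdot$ on $\Div(X)\otimes\QQ_p$.

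For $\deg c\ge0$, the map $f\mapsto(\rho(c)^{-1}f)^{q^{\deg c}}$ is an $\FF$-linear endomorphism of the field $F$. It defines a purely inseparable morphism $\phi_c:X\to X$ of degree $q^{\deg c}$, and $\phi_{cc'}=\phi_c\phi_{c'}$. On closed points $\phi_c$ acts as $\rho(c)$. So a point above $P\notin S$ is fixed by $\phi_c$ if and only if $c$ is a power of $\varpi_P$. For $\deg c>0$ all fixed points are simple, and we put
\[
B_c:=\Fix(\phi_c)-\phi_c(o)\in\Div(X),\qquad\Delta_c:=\{(\phi_c(w),w)\mid w\in X\}.
\]
The $\Delta_c$ are distinct correspondences.

Choose a positive power $\tau$ of $\varpi$ with $\phi_\tau(o)=o$. Any positive power of $\tau$ would serve equally well. Put $Q:=q^{\deg\tau}$ and $\phi:=\phi_\tau$. The fixed field of $\rho(\tau)$ gives a model of $X$ over $\FF_Q$ with Frobenius $\phi$. We are thus in the setting of Section~\ref{sec:FP}, with $K\subset\CC_v$.

The maps $\phi_{c*}$ define a ring homomorphism $\QQ[C]\to\End(\Jac X)\otimes\QQ$. Denote its kernel by $\cI$, and write $\tr W$ for the trace of the image of $W\in\QQ[C]$. We use the following results of Weil (see \cite{Mi86}):
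\begin{itemize}
\item $\deg B_c=q^{\deg c}-\tr c$, and the eigenvalues of $\phi_*$ have absolute value $Q^{1/2}$.
\item The Rosati involution $\dagger$ sends $\phi_{c*}$ to $q^{\deg c}\phi_{c*}^{-1}$, and $\tr(\alpha\alpha^\dagger)>0$ for $\alpha\ne0$.
\item A divisor on $X\times X$ which induces zero on $\Jac X$ is linearly equivalent to one of the form $D_1\times X+X\times D_2$.
\end{itemize}

\subsection{Factorization of the factorials}
We identify a function $W$ on $C$ with the formal sum $\sum W(c)\,c$. If the degrees in its support are bounded above, put
\[
B(W):=\sum_{\deg c>0}W(c)B_c .
\]
Let
\[
\Theta:=\sum_{c\in C}\nu(c)\,c^{-1},\qquad Z:=(1-Q\tau^{-1})\Theta .
\]
By \eqref{eq:RR}, $Z$ lies in $\QQ[C]$.

\begin{lemma}\label{lem:stirling}
There is $\kappa\in\Div(X)\otimes\QQ$ such that
\[
\epsilon(c):=\cD(c)-B(c\Theta)-q^{\deg c}\kappa
\]
takes only finitely many values for $\deg c\ge0$.
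\end{lemma}

\begin{proof}
The coefficients of $\cD(c)$ at $v$ and $\infty$ are zero. For another place $P$, let $\Psi^P$ be obtained from $\Psi$ by replacing $\Psi_P$ with $i_P^{-1}\mathbf 1_{\cO_P}$. For an idele $\alpha$ we have $\Psi(\alpha)\ord_P\alpha_P=\sum_{j\ge1}\Psi^P(\alpha\varpi_P^{-j})$, whence
\begin{equation}\label{eq:legendre}
\ord_P\cD(c)=\sum_{j\ge1}\nu_{\Psi^P}(c\varpi_P^{-j}).
\end{equation}
If $P\notin S$, then $\Psi^P=\Psi$, and \eqref{eq:legendre} is also the coefficient of
\[
B(c\Theta)=\sum_{\deg b>0}\nu(cb^{-1})B_b
\]
at each point above $P$. So $\cD(c)-B(c\Theta)$ is supported on the finite set of points above $S$.

By \eqref{eq:RR}, the real series $\sum_{c\in C}|\nu_\Phi(c)-\mu_\Phi q^{\deg c}|$ converges for $\Phi=\Psi$ and $\Phi=\Psi^P$. Therefore \eqref{eq:legendre} is a fixed rational multiple of $q^{\deg c}$ plus $O(1)$. Likewise, the coefficient of $B(c\Theta)$ at a point $w$ above $S$ is
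\[
\mu_\Psi\,q^{\deg c}\sum_{\deg b>0}q^{-\deg b}\ord_wB_b+O(1).
\]
The last series has a rational sum, since $\ord_wB_b$ depends only on $b$ modulo a subgroup of finite index. We can thus choose a rational $\kappa$ supported above $S$ for which $\epsilon(c)$ is bounded. The coefficients of $\epsilon(c)$ have a common denominator, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:stick}
We have $Z\in\cI$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stirling}, the divisor $\cD(c)-Q\cD(c\tau^{-1})-B(cZ)$ has bounded degree as $\deg c\to\infty$. The degree of $\cD(c)$ on $X$ is $[F:k\FF]\,\nu(c)\deg c$. So for large $\deg c$, the degree of $\cD(c)-Q\cD(c\tau^{-1})$ is a constant multiple of $q^{\deg c}$. The same is true of $\deg B(cZ)+\tr(cZ)$. Hence
\[
\tr(cZ)=\lambda q^{\deg c}+O(1)
\]
for a constant $\lambda$. Fix $b\in C$. Then $n\mapsto\tr(b\tau^nZ)$ is an exponential polynomial on $\ZZ$ whose characteristic roots have absolute value $Q^{1/2}$. It follows first that $\lambda=0$, and then that this sequence, being bounded for $n\geq0$, vanishes identically. Thus $\tr(bZ)=0$ for all $b\in C$. The image of $\QQ[C]$ is stable under the Rosati involution, so positivity gives $Z\in\cI$.
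\end{proof}

\subsection{Chowla--Selberg-type formula}

\begin{lemma}\label{lem:kernel}
Let $W\in\cI$ be supported in positive degrees. There are an integer $h\ge1$ and a kernel $f$ such that the correspondences contribute $h\sum W(c)\Delta_c$ to $\dv f$, and
\[
f[n]=\un{B(\tau^nW)}^h\qquad(n\gg0).
\]
\end{lemma}

\begin{proof}
Put $D_0:=\infty$ if $v$ is finite, and $D_0:=\infty-\dv\pi_\infty$ if $v=\infty$. This divisor has positive degree and avoids $o$. Also $\phi^*D_0=QD_0$ and $\un{D_0}=1$.

The divisor $\sum W(c)\Delta_c$ induces zero on the Jacobian, so it is $\QQ$-linearly equivalent to some $D_1\times X+X\times D_2$. Restriction to $X\times\{o\}$ shows that we may take $D_1=\sum W(c)\phi_c(o)$. As classes of degree zero are torsion, we may take $D_2=\lambda D_0$ with $\lambda\in\QQ$. Thus there are $h$ and $f$ with
\[
\dv f=h\Big(\sum_cW(c)\big(\Delta_c-\phi_c(o)\times X\big)-\lambda\,X\times D_0\Big).
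\]
The restriction of $f$ to $X\times\{o\}$ has divisor zero, and we scale $f$ to make it $1$. Pulling back by $(1,\phi^n)$ gives $\dv f[n]=h(B(\tau^nW)-\lambda Q^nD_0)$. For large $n$, the element $f[n]$ is a one-unit and so equals $\un{\dv f[n]}$.
\end{proof}

For $W\in\cI$ and $n\in\ZZ$ put
\[
R_n(W):=\prod_{i\ge0}\un{B(\tau^{n-i}W)}^{Q^i}\in\bar k^\times ,
\]
a finite product. We have $R_n(W)=R_{n-1}(W)^Q\un{B(\tau^nW)}$. The last factor tends to $1$, by Lemma~\ref{lem:kernel} applied to $\tau^jW$ for a large $j$. Hence
\begin{equation}\label{eq:Rn}
R_n(W)\to1\qquad(n\to\infty).
\end{equation}
Fix a set $\cR$ of representatives of $C/\tau^{\ZZ}$ such that $bZ$ is supported in positive degrees for all $b\in\cR$.

\begin{theorem}\label{thm:CS}
For $b\in\cR$ and all large $n$,
\begin{equation}\label{eq:CS}
G(b\tau^n)=R_n(bZ)\cdot\un\kappa^{q^{\deg b}Q^n}.
\end{equation}
Consequently, for all $\fd$ and $m$, some positive power $(\un\fd\Pi(m))^h$ is a Frobenius product. Its exponent along $\Delta_c$ is $h\cdot(\hat mZ)(c)$ for $\deg c\gg0$, where
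\[
\hat m(c):=\sum_{j\ge0}Q^jm(c\tau^j)\in\QQ_p .
\]
\end{theorem}

\begin{proof}
Since $\Theta=\sum_{i\ge0}Q^i\tau^{-i}Z$, we have $\un{B(b\tau^n\Theta)}=R_n(bZ)$. So the quotient of the two sides of \eqref{eq:CS} is $\un{\epsilon(b\tau^n)}$. It takes finitely many values by Lemma~\ref{lem:stirling}. It tends to $1$, because both sides do, by Lemma~\ref{lem:stick} and \eqref{eq:Rn}. This proves \eqref{eq:CS}.

Let $f_b$ be a kernel attached to $bZ$ by Lemma~\ref{lem:kernel}, with the same integer $h_0$ for all $b\in\cR$. For a large $n_0$ and $n\ge n_0$,
\[
R_n(bZ)=R_{n_0-1}(bZ)^{Q^{n-n_0+1}}\prod_{i=n_0}^nf_b[i]^{Q^{n-i}/h_0}.
\]
Insert this in \eqref{eq:CS} and collect the powers of each $f_b[i]$. We get
\[
\un\fd\,\Pi(m)=\un{\fd'}\prod_{b\in\cR}\prod_{i\ge n_0}f_b[i]^{\hat m(b\tau^i)/h_0}
\]
with $\fd'\in\Div(X)\otimes\QQ_p$. A suitable positive power has all its exponents in $\ZZ_p$ and turns $\un{\fd'}$ into a product of $\ZZ_p$-powers of one-units in $F$. Finally $\ord_{\Delta_c}f_b^{(i)}=h_0\cdot(b\tau^iZ)(c)$, which gives the stated exponents.
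\end{proof}

The next consequence plays the role of both the reflection formula and the Gross--Koblitz formula.

\begin{corollary}\label{cor:GK}
If $m$ is $\tau$-invariant and $mZ=0$, then $\Pi(m)\in\bar k^\times$.
\end{corollary}

\begin{proof}
Put $m_0=\sum_{b\in\cR}m(b)b$. The hypothesis says that $m_0Z$ maps to zero in $\QQ[C/\tau^\ZZ]$. So $m_0Z=(1-\tau)W$ with $W\in\QQ[C]$. Since $1-\phi_*$ is an isogeny, $W\in\cI$. Put $\lambda=\sum_{b\in\cR}m(b)q^{\deg b}\in\QQ$. By \eqref{eq:CS} and \eqref{eq:Rn},
\[
\Pi(m)\sim\prod_{n\ge0}\frac{R_n(W)}{R_{n+1}(W)}\un\kappa^{\lambda Q^n}=R_0(W)\,\un\kappa^{\lambda/(1-Q)}\in\bar k^\times.\qedhere
\]
\end{proof}

\section{Algebraic relations among the \texorpdfstring{$v$}{v}-adic gamma values}\label{sec:relations}

Throughout this section we assume Theorem~\ref{thm:FP}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}
By \eqref{eq:normal} and Theorem~\ref{thm:CS}, positive powers of the given values are algebraic multiples of Frobenius products on one curve. The group they generate in $\CC_v^\times/\bar k^\times$ is free of finite rank, and by Theorem~\ref{thm:FP}(1) a basis is algebraically independent. This proves (1).

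For (2), let $\chi:C\to\CC^\times$ be a homomorphism. Regarded as a formal sum, it satisfies $\chi Z=\hat Z(\chi)\chi$, where $\hat Z(\chi):=\sum_cZ(c)\chi(c)^{-1}$. Suppose first that $|\chi(c)|=T^{\deg c}$ with $T<1/q$. Then
\[
\sum_{c\in C}\nu(c)\chi(c)=\#(k^\times\cap U)\prod_P\ \sum_{b\in k_P^\times/U_P}\Psi_P(b)\chi(b).
\]
The local sum is $1$ at $v$ and $\infty$. Elsewhere it is the Euler factor $L_P(\chi)$, which is $(1-\chi(\varpi_P))^{-1}$ if $\chi$ is unramified at $P$, and $1$ if not. With $L(\chi)=\prod_PL_P(\chi)$, we get
\begin{equation}\label{eq:L}
\hat Z(\chi)=\#(k^\times\cap U)\,\big(1-Q\chi(\tau)\big)\,L(\chi)\prod_{P\in\{v,\infty\}}L_P(\chi)^{-1}.
\end{equation}
We draw two conclusions.

First, $\hat Z$ is nonzero on this Zariski dense set of $\chi$, so $Z$ is not a zero divisor in $\QQ[C]$. Being integral over $\QQ[\tau^{\pm1}]$, it therefore divides a nonzero element of $\QQ[\tau^{\pm1}]$.

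Second, \eqref{eq:L} continues to all $\chi$. If $\chi$ has finite order, then by Weil's theorem the rational function $T\mapsto L(\chi T^{\deg})$ is regular and nonzero at $T=1$, except for a simple pole when $\chi=1$. Moreover, $L_P(\chi T^{\deg})^{-1}$ vanishes at $T=1$ exactly when $\chi$ is trivial on $k_P^\times$, and the zero is simple. So for $\chi$ of finite order,
\begin{equation}\label{eq:zeros}
\hat Z(\chi)=0\iff
\begin{cases}\chi|_{k_\infty^\times}=1\text{ or }\chi|_{k_v^\times}=1,&\text{if $v$ is finite,}\\
\chi|_{k_\infty^\times}=1\text{ and }\chi\ne1,&\text{if }v=\infty.\end{cases}
\end{equation}
Thus $m$ is standard if and only if it agrees in large degree with a linear combination of the characters in \eqref{eq:zeros}.

Suppose that $m$ is standard. After changing it in degrees bounded above, we may assume that it equals such a combination. Choose $\tau$ so that $m$ is $\tau$-invariant. Then $mZ=0$, and $\Pi(m)$ is algebraic by Corollary~\ref{cor:GK}. In view of Lemma~\ref{lem:elem}, it only remains to show that $m$ is standard whenever $\un\fd\Pi(m)$ is algebraic.

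In that case, Theorems~\ref{thm:CS} and~\ref{thm:FP}(2) show that $(\hat mZ)(c)\to0$ in $\QQ_p$ as $\deg c\to\infty$. The same then holds for $mZ=(1-Q\tau^{-1})\hat mZ$. But $mZ$ takes finitely many values, so it vanishes in large degree. By the first conclusion above, each sequence $n\mapsto m(b\tau^n)$ eventually satisfies a nontrivial linear recurrence. Having finitely many values, it is eventually periodic. So in large degree $m=\sum\alpha_\chi\chi$, a finite combination of characters of finite order. The periodic function $\sum\alpha_\chi\hat Z(\chi)\chi$ vanishes in large degree, hence everywhere. Therefore $\alpha_\chi\hat Z(\chi)=0$ for all $\chi$, and $m$ is standard.\qed

\subsection{Explicit transcendence degrees}\label{sec:explicit}

\begin{proof}[Proof of Theorem~\ref{thm:ari}]
Take $U=\prod\cO_P^\times$, so that $C$ is the divisor class group of $k$. Since $\un\cdot$ kills $\FF_q^\times$, we have $g_n(\Phi_0)^{q-1}=G(\varpi^n)$. The $(q-1)$-st power of a monomial in the given values is therefore $\sim\Pi(m)$, where $m$ is supported on $\varpi^\ZZ$ and $c_n:=m(\varpi^n)$ is the corresponding combination of digit sequences. By Theorem~\ref{thm:main}, we must show that $m$ is standard if and only if $(c_n)\in\mathcal P_v$.

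If $v=\infty$, a $\varpi$-invariant function supported on $\varpi^\ZZ$ has sum zero only if it vanishes, so the claim holds.

If $v$ is finite and principal, then $\varpi_v=\varpi^{d_v}$ in $C$. So $m$ is standard if and only if it is $\varpi^{d_v}$-invariant in large degree.

If $v$ is finite and not principal, then $\varpi_v\notin\varpi^\ZZ$. For standard $m$, the function $m(c\varpi)-m(c)$ is $\varpi_v$-invariant in large degree and supported on $\varpi^\ZZ$. Hence it vanishes in large degree, and $(c_n)$ is eventually constant. The converse is clear.

Finally, the digit sequences of the $y$ with $(q^\ell-1)y\in\ZZ$ span the eventually $\ell$-periodic sequences. For finite $v$, these have rank $\ell-\gcd(\ell,d_v)$ modulo $\mathcal P_v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
Here $\pi_\infty=1/\theta$ and $\Sigma=\{1\}$. Take $U_\infty=1+\pi_\infty\cO_\infty$ and $U_P=\cO_P^\times\cap(1+\fn\cO_P)$ for finite $P$. Identify $C$ with $(A/\fn)^\times\times\ZZ$ by sending $\varpi$ to $(1,1)$ and $b\in\prod_{P\ne\infty}\cO_P^\times$ to $(b^{-1}\bmod\fn,0)$. The image of $k_\infty^\times$ is that of $\FF_q^\times\times\ZZ$, and the image of $k_v^\times$ is generated by $(v,\deg v)$.

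The digits of the given $y$ are eventually $\ell$-periodic. So in \eqref{eq:normal}, $\fd$ is rational and $m$ is $\varpi^\ell$-invariant in large degree. Conversely, let $b_0$ be the idele equal to $\fn$ at the primes dividing $\fn$ and to $1$ elsewhere. Since $\bigotimes_{P\mid\fn}\Psi_P$ is a function on $A/\fn$, each $\Psi(bb_0\,\cdot)$ with $b$ as above is a rational combination of the $\Phi_x$ with $\fn x\in A$. Take $y=q^i/(1-q^\ell)$ for $0\le i<\ell$ and use \eqref{eq:G-g}. We find that the $\QQ$-span of our values in $\CC_v^\times/\bar k^\times$ consists of all $\Pi(m)$ with $m$ invariant under $\varpi^\ell$. By Theorem~\ref{thm:main}, the transcendence degree is the number of characters of $C/\varpi^{\ell\ZZ}$ not listed in \eqref{eq:zeros}.
\end{proof}

\section{Transcendence theory of unipotent products}\label{sec:unip}

From now on, $(X,\phi,o)$ is any triple as in Section~\ref{sec:FP}.

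\subsection{Notation and statement}
Let $\ord$ be the valuation of $K$ and $\cO=\FF[\![t]\!]$. The height $\hgt r$ of $r\in F$ is the degree of its polar divisor. It is subadditive for sums and products. For $r\neq0$ we have $\hgt r^{-1}=\hgt r$ and $|\ord r|\le\hgt r$. For $f\in\cF$ and a nonzero convergent series $\psi$,
\begin{equation}\label{eq:size}
\hgt f[n]=O(Q^n),\qquad\ord\psi[n]=Q^n\ord_z\psi+O(1).
\end{equation}

Fix $J\ge1$. For a ring $R$, let $\WW(R)$ be the multiplicative group $1+sR[s]/(s^{J+1})$. The \emph{coordinates} of an element are its coefficients of $s,\dots,s^J$. A \emph{pole} of an element of $\WW(\cF)$ is a point of $X(\bar F)$ at which some coordinate has a pole. An element and its inverse have the same poles.

Fix $\gamma_1,\dots,\gamma_h\in\WW(\cF)$, not necessarily distinct, such that for each $i$:
\begin{itemize}
\item[(a)] the coordinates of $\gamma_i$ lie in $zF[\![z]\!]$;
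\item[(b)] at some point, the first coordinate of $\gamma_i$ has a pole and no other coordinate has a pole of higher order.
\end{itemize}
A \emph{pattern} is a tuple $\bI=(I_1,\dots,I_h)$ of subsets of $\ZZ_{\ge0}$ such that the elements $\gamma_i^{(n)}$, indexed by the pairs $(i,n)$ with $n\in I_i$, have pairwise disjoint sets of poles.

\begin{theorem}\label{thm:unip}
Let $\bI$ be a pattern whose sets $I_i$ are infinite and consist of sufficiently large integers. Then the $hJ$ coordinates of
\[
g:=\Big(\prod_{n\in I_i}\gamma_i[n]\Big)_{1\le i\le h}\in\WW^h(K)
\]
are algebraically independent over $F$.
\end{theorem}

Let $Y=(Y_{i,j})$ be the coordinates on $\WW^h$, and call $Y_{i,1},\dots,Y_{i,J}$ the $i$-th \emph{block}. We regard $\gamma_i$ as a point of the $i$-th factor. Give $Y_{i,j}$ weight $j$, and order monomials by weight and then lexicographically. A translation of $\WW^h$ changes $Y_{i,j}$ by terms of lower weight, so it preserves the leading term of every polynomial.

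If the coordinates of a point are algebraically dependent over a field, there is a unique relation over that field with leading coefficient $1$ and least possible leading monomial. We call it the \emph{minimal relation}. It is compatible with translation by points rational over that field.

\subsection{Functional independence}

\begin{lemma}\label{lem:inv}
If $P\in F[Y]$ satisfies $P(\gamma_i^{(n)}Y)=P(Y)$ for some $n$, then $P$ does not involve the $i$-th block.
\end{lemma}

\begin{proof}
Assume $P\neq0$. Counting weights in the $i$-th block only, let $P^*$ be the part of $P$ of highest weight $w$. Let $\delta_\lambda$ be the automorphism $s\mapsto\lambda s$ of the $i$-th factor. The polynomial $\lambda^wP(\delta_\lambda^{-1}Y)$ is congruent to $P^*$ modulo $\lambda$ and invariant under translation by $\delta_\lambda\gamma_i^{(n)}$.

Given $c\in\bar F^\times$, let $\lambda$ be $c$ divided by the first coordinate of $\gamma_i^{(n)}$. Property (b) also holds for $\gamma_i^{(n)}$. At the point it provides, $\lambda$ vanishes and $\delta_\lambda\gamma_i^{(n)}$ takes the value $1+cs$. So $P^*$ is invariant under all $1+cs$ in the $i$-th factor. These generate $\WW(\bar F)$, because polynomials over $\bar F$ split. Hence $w=0$.
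\end{proof}

For a pattern $\bI$, put
\[
T_{\bI}:=\Big(\prod_{n\in I_i}\gamma_i^{(n)}\Big)_{1\le i\le h}\in\WW^h(F[\![z]\!]).
\]

\begin{proposition}\label{prop:func}
The coordinates of $T_\bI$ in the blocks $i$ with $I_i$ infinite are algebraically independent over $\cF$.
\end{proposition}

\begin{proof}
Discard the other blocks, and suppose that there is a relation. Write $T_\bI=\prod_{n\ge0}\beta_n$, where $\beta_n$ is the product of the $\gamma_i^{(n)}$ with $n\in I_i$. Let $P_n$ be the minimal relation over $\cF$ of $T_n:=\prod_{j\ge n}\beta_j$. Then
\begin{equation}\label{eq:Pn}
P_{n+1}(Y)=P_n(\beta_nY).
\end{equation}
The coordinates of $T_n$ and the field $\cF^{(n)}:=\{f^{(n)}\mid f\in\cF\}$ lie in $F(\!(z^{Q^n})\!)$. The elements $z^j$ with $0\le j<Q^n$ are linearly independent over $F(\!(z^{Q^n})\!)$ and form a basis of $\cF$ over $\cF^{(n)}$. If we expand $P_n$ in this basis, each component is a relation for $T_n$. The component of $1$ has the same leading term as $P_n$, so $P_n\in\cF^{(n)}[Y]$ by uniqueness.

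For $\alpha\in X(\bar F)$, let $m_n(\alpha)\ge0$ be the largest pole order at $\alpha$ of a coefficient of $P_n$. We have just seen that $Q^n\mid m_n(\alpha)$. By \eqref{eq:Pn}, $m_{n+1}(\alpha)=m_n(\alpha)$ unless $\alpha$ is a pole of $\beta_n$, and this happens for at most one $n$. So the sequence $m_n(\alpha)$ changes at most once, and its final value is $0$. In particular it vanishes identically if $m_0(\alpha)=0$.

As $P_0$ has finitely many poles, $P_n$ has none for large $n$, that is, $P_n\in F[Y]$. Setting $z=0$ in \eqref{eq:Pn} shows that these $P_n$ all equal one polynomial $P$. For large $n\in I_i$, write $\beta_n=\gamma_i^{(n)}\beta$. Then
\begin{equation}\label{eq:separate}
P(\gamma_i^{(n)}Y)=P(\beta^{-1}Y).
\end{equation}
Since $\gamma_i^{(n)}$ and $\beta$ have no common pole, the coefficients in \eqref{eq:separate} lie in $F$. Setting $z=0$ shows that both sides are $P(Y)$. By Lemma~\ref{lem:inv}, $P$ involves no block at all, which is absurd.
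\end{proof}

\subsection{Specialization}
Let $N$ run through an infinite set of positive integers. Call a sequence $(u_N)$ in $K$ \emph{negligible} if $Q^{-N}\ord u_N\to\infty$.

\begin{lemma}\label{lem:pade}
Let $\psi_1,\dots,\psi_m$ be convergent series, linearly independent over $\cF$. Let $r_{i,N}\in F$ have height $O(Q^N)$. If $\sum_ir_{i,N}\psi_i[N]$ is negligible, then all $r_{i,N}$ vanish for large $N$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Dividing by a series of least order, we may assume that $\psi_1=1$ and $\psi_i\in F[\![z]\!]$. Choose $M$ with $\sum_i\hgt r_{i,N}\le MQ^N$, and an integer $M'>2M$. For large $D$ there are $A_1,\dots,A_m\in H^0(X_F,\cO_{X_F}(D\cdot o))$, not all zero, with
\[
\ord_z(A_i-A_1\psi_i)\ge M'\qquad(2\le i\le m).
\]
Indeed, these are $(m-1)(D+M')$ linear conditions on a space of dimension $mD+O(1)$. Put
\[
\lambda_N:=\sum_ir_{i,N}A_i[N]=A_1[N]\sum_ir_{i,N}\psi_i[N]+\sum_ir_{i,N}(A_i-A_1\psi_i)[N].
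\]
The second expression gives $\ord\lambda_N\ge(M'-M)Q^N-O(1)$. Each $A_i$ is an $F$-linear combination of functions of the second variable with poles only at $o$, and $\phi^{-1}(o)=\{o\}$. So the first expression shows that the poles of $\lambda_N\in F$ away from $o$ have total order at most $MQ^N+O(1)$. Hence $\lambda_N=0$ for large $N$.

Choose $l$ with $A_l\ne0$. For large $N$,
\[
\sum_{i\ne l}r_{i,N}(A_l\psi_i-A_i\psi_l)[N]=A_l[N]\sum_ir_{i,N}\psi_i[N],
\]
which is negligible. The $m-1$ series on the left are linearly independent over $\cF$. By induction, $r_{i,N}=0$ for $i\ne l$ and large $N$. Then $\lambda_N=0$ gives $r_{l,N}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unip}]
By induction on $h$, we may assume that the coordinates in any $h-1$ blocks of $g$ are algebraically independent. Suppose that $g$ has a minimal relation $P\in F[Y]$. Then $P$ involves every block.

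By (a), there is an integer $M\geq0$ such that all coordinates of all $\gamma_i$ lie in $\zeta\cO[\![\zeta]\!]$, where $\zeta:=z/t^M$. So the series attached to any pattern has coordinates in $\cO[\![\zeta]\!]$. If two patterns agree on $[0,n)$, their series agree modulo $\zeta^{Q^n}$.

Let $\bI-N$ consist of the sets $\{n\ge0\mid n+N\in I_i\}$. It is a pattern, because $\phi$ is bijective on $X(\bar F)$. We have
\[
g=g_N\cdot T_{\bI-N}[N],\qquad g_N:=\Big(\prod_{n\in I_i,\ n<N}\gamma_i[n]\Big)_i\in\WW^h(F\cap\cO),
\]
and $g_N\to g$. The polar divisor of a coordinate of $g_N$ is bounded by the sum of the polar divisors of all coordinates of its factors. So, with $I=\bigcup I_i$, the coordinates of $g_N$ have height
\begin{equation}\label{eq:hgN}
O\Big(\sum_{n\in I,\ n<N}Q^n\Big).
\end{equation}
The set of patterns is compact for pointwise convergence. Call $\bI^*$ a \emph{limit pattern} if $\bI-N\to\bI^*$ along some sequence $N\to\infty$. Along that sequence, with $T^*:=T_{\bI^*}$, the relation $P(g)=0$ implies that
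\begin{equation}\label{eq:negl}
P(g_N\cdot T^*[N])\quad\text{is negligible.}
\end{equation}

\emph{Case 1: some limit pattern contains an infinite set.} Write $Y=(Y',Y'')$, where $Y'$ consists of the blocks with $I_i^*$ infinite. Split $T^*=(T',T'')$, $g_N$ and $g$ in the same way. The coordinates of $T''$ lie in $\cF$. By \eqref{eq:size} and \eqref{eq:hgN}, the polynomial
\[
P(g_N'Y',\ g_N''T''[N])\in F[Y']
\]
has bounded degree and coefficients of height $O(Q^N)$. The monomials in the coordinates of $T'$ are linearly independent over $\cF$ by Proposition~\ref{prop:func}. So \eqref{eq:negl} and Lemma~\ref{lem:pade} show that this polynomial is zero for large $N$. Then $P(Y',g_N''T''[N])=0$ too, and in the limit $P(Y',g'')=0$ identically in $Y'$. The induction hypothesis gives $P=0$, a contradiction.

\emph{Case 2: all limit patterns consist of finite sets.} Then the gaps of $I$ are unbounded. Choose a sequence of $N\in I$ whose distance from the preceding element of $I$ tends to infinity, and along which $\bI-N$ has a limit $\bI^*$. Then $0\in I_i^*$ for some $i$. By \eqref{eq:hgN}, the coordinates of $g_N$ have height $o(Q^N)$. Expand
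\[
P(Y\cdot T^*)=\sum_{j\ge0}P_j(Y)z^j,\qquad P_j\in F[Y],\quad P_0=P.
\]
We claim that, for each $j$, we have $P_j(g_N)=0$ for large $N$. If this holds for all smaller indices, then \eqref{eq:negl} gives $\ord P_j(g_N)\ge Q^N-O(1)$. Since $P_j(g_N)$ has height $o(Q^N)$, it vanishes, which proves the claim.

In the limit we get $P_j(g)=0$. For $j\ge1$, all monomials of $P_j$ are smaller than the leading monomial of $P$, so $P_j=0$. Thus $P(YT^*)=P(Y)$. Write $T^*=\gamma_i\beta$, where $\beta\in\WW^h(\cF)$ has no pole in common with $\gamma_i$. As in \eqref{eq:separate}, we obtain $P(\gamma_iY)=P(Y)$. By Lemma~\ref{lem:inv}, $P$ does not involve the $i$-th block, a contradiction.
\end{proof}

\section{Hyperderivatives of Frobenius products}\label{sec:hyper}

\subsection{Decomposition into unipotent products}
The hyperderivatives on $K$ are defined by $u(t+s)=\sum_j\partial^j(u)s^j$. Their common constants are $\FF$. Let $\Fa$ be the algebraic closure of $F$ in $K$. Both $F$ and $\Fa$ are separable over $\FF(t)$, hence stable under all $\partial^j$. The map
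\[
\cL u:=\sum_{j\ge0}\frac{\partial^ju}{u}s^j
\]
is a homomorphism $K^\times\to1+sK[\![s]\!]$, continuous in each coefficient. We also write $\cL u$ for its image in $\WW(K)$. Note that $\WW$ is killed by every power of $p$ exceeding $J$.

We let $\partial^j$ act on $\cF$ through the first factor, that is, coefficientwise in $F(\!(z)\!)$. It preserves the local rings of $X_F$ and commutes with $f\mapsto f^{(n)}$. So $\cL f\in\WW(\cF)$ is regular wherever $f$ is a unit. It is also regular at every constant point, since such a point has a local equation killed by all $\partial^j$ with $j>0$. Finally, pullbacks by $\phi^n$ are $Q^n$-th powers, so
\begin{equation}\label{eq:commute}
\cL(f[n])=(\cL f)[n]\quad\text{in }\WW(F),\qquad n\gg0 .
\end{equation}

In positive genus, the poles of an element of $\WW(\cF)$ cannot be prescribed at will. The next lemma removes the obstruction.

\begin{lemma}\label{lem:H1}
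There are an integer $a\ge0$ and a connected finite \'etale cover $X'\to X$, defined over $\FF_Q$ and with an $\FF_Q$-rational point $o'$ above $o$, such that pullback along $X'\to X\xrightarrow{\phi^a}X$ kills the Zariski cohomology group $H^1(X_F,\WW)$.
\end{lemma}

\begin{proof}
For $J=1$, the group is $F\otimes_\FF H^1(X,\cO_X)$. The space $H^1(X,\cO_X)$ is the sum of a part on which Frobenius is nilpotent and a part spanned by the classes of \'etale $\ZZ/p$-covers \cite{Se58}. For large $a$, the image of $\phi^{a*}$ is the second part. It is killed by the maximal abelian \'etale cover of exponent $p$. With a point above $o$, this cover is unique up to unique isomorphism, so it descends to $\FF_Q$ together with that point.

In general, the sheaf $\WW$ is an iterated extension of $J$ copies of the structure sheaf. Apply the first case $J$ times, each time to the curve last constructed, and use that covers defined over $\FF_Q$ commute with Frobenius.
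\end{proof}

\begin{proposition}\label{prop:jets}
Let $u_1,\dots,u_r$ be Frobenius products with exponents $\mathbf e=(e_1,\dots,e_r)$, and let $p^j>J$. Let $\Lambda$ be the set of nonzero $b\in(\ZZ/p^j)^r$ such that $\mathbf e(\Delta)\equiv b$ for infinitely many $\Delta$. Then there are $c_i\in\WW(\Fa)$ and $g_b\in\WW(K)$ such that
\[
\cL u_i=c_i\prod_{b\in\Lambda}g_b^{\,b_i}\qquad(1\le i\le r),
\]
and the coordinates of all the $g_b$ are algebraically independent over $\Fa$.
\end{proposition}

\begin{proof}
The correspondences in the divisors of the kernels involved lie in finitely many orbits under $1\times\phi$. In each of these choose a member $\Delta_l$ whose first projection is inseparable, and a local equation $\eta_l$ for it.

We claim that $\partial^1\eta_l$ is a unit at $\Delta_l$. On $\Delta_l$ we have $dt=0$, and hence $dz\ne0$. As $d\eta_l$ restricts to zero on $\Delta_l$, the derivative $\partial\eta_l/\partial z$ vanishes there. But $\Delta_l$ is generically smooth, so the other partial derivative does not vanish, as claimed. It follows that, for every $n\ge0$, $\partial^1\eta_l^{(n)}$ is a unit at $\Delta_{l,n}:=(1\times\phi)^{-n}\Delta_l$. Thus $\eta_l^{(n)}$ is a local equation for $\Delta_{l,n}$.

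The obstruction to finding an element of $\WW(\cF)$ which is regular away from $\Delta_l$, and whose quotient by $\cL\eta_l$ is regular at $\Delta_l$, lies in $H^1(X_F,\WW)$. Take $X'$ and $a$ from Lemma~\ref{lem:H1}, and replace $(\Delta_l,\eta_l)$ by $(\Delta_{l,a},\eta_l^{(a)})$. We obtain $\gamma_l\in\WW(F(X'))$ which is regular away from the points above $\Delta_l$, and such that $\gamma_l/\cL\eta_l$ is regular at those points. Normalize it by $\gamma_l(o')=1$.

The completion of $X'$ at $o'$ is again $K$, so $\FF(X')\subset\Fa$. On $(X',o')$, the element $\gamma_l$ satisfies (a). It satisfies (b) as well: above $\Delta_l$ its coordinates have at most simple poles, and the first one has a pole.

Let $f$ be one of the kernels. For large $n$,
\[
\cL f^{(n)}=\prod_l\prod_{n'\ge0}\big(\gamma_l^{(n')}\big)^{\ord_{\Delta_{l,n'}}f^{(n)}},
\]
because the quotient of the two sides is regular on the complete curve $X'_F$ and equals $1$ at $o'$. The exponents are unchanged when $n$ and $n'$ are both increased by one. Evaluating one such identity at $z=t^{Q^N}$ for large $N$, and using \eqref{eq:commute}, we get
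\[
\cL(f[n])=\prod_{l,n'}\gamma_l[n']^{\ord_{\Delta_{l,n'}}f^{(n)}}\qquad(n\gg0).
\]
Since $\WW$ is killed by $p^j$, the map $\cL$ sends $\ZZ_p$-powers of one-units in $F$ into $\WW(F)$. Multiplying these identities, we therefore find that for a large $n_1$,
\[
\cL u_i\in\WW(\Fa)\cdot\prod_l\prod_{n\ge n_1}\gamma_l[n]^{e_i(\Delta_{l,n})}.
\]
Put $I_{l,b}:=\{n\ge n_1\mid\mathbf e(\Delta_{l,n})\equiv b\}$, and enlarge $n_1$ so that each of these sets is empty or infinite. The $\Delta_{l,n}$ are distinct, so the nonempty $I_{l,b}$, each paired with $\gamma_l$, form a pattern. By Theorem~\ref{thm:unip} on $X'$, the corresponding products $g_{l,b}:=\prod_{n\in I_{l,b}}\gamma_l[n]$ have algebraically independent coordinates. A nonzero $b$ lies in $\Lambda$ exactly when some $I_{l,b}$ is nonempty. We may thus take $g_b:=\prod_lg_{l,b}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:FP}}\label{sec:proof-FP}
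We first recall Kolchin's argument.

\begin{lemma}\label{lem:kolchin}
Let $\FF\subset M\subset K$ be a field stable under all $\partial^j$. Let $w_1,\dots,w_m\in K^\times$ satisfy $\cL w_i\in M[\![s]\!]$ and be pairwise distinct modulo $M^\times$. Then they are linearly independent over $M$.
\end{lemma}

\begin{proof}
Take a shortest relation and absorb its coefficients into the $w_i$, so that it reads $\sum w_i=0$. Then $\sum w_i\cL w_i=0$, and hence $\sum_{i\ge2}w_i(\cL w_i-\cL w_1)=0$. By minimality, $\cL w_2=\cL w_1$. So $w_2/w_1\in\FF$, a contradiction.
\end{proof}

Let $u_1,\dots,u_r$ be Frobenius products with exponents $\mathbf e$. Let $E$ be the field generated over $\Fa$ by all $\partial^ju_i/u_i$. For any $u\in K^\times$, the element $\partial^l(\partial^ju/u)$ is a universal polynomial in the coefficients of $\cL u$. In particular, $E$ is stable under hyperderivatives.

\begin{proposition}\label{prop:E}
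If $u=u_1^{n_1}\cdots u_r^{n_r}$ lies in $E$, then its exponents $\sum n_ie_i(\Delta)$ tend to zero, and $\cL u\in\Fa[\![s]\!]$.
\end{proposition}

\begin{proof}
Choose a power $q'$ of $p$ such that $u$ lies in the field generated over $\Fa$ by the $\partial^ju_i/u_i$ with $j<q'$. Let $b\in\ZZ_p^r$ be a cluster point of $\mathbf e$, that is, a point each neighbourhood of which contains $\mathbf e(\Delta)$ for infinitely many $\Delta$. Put $\lambda:=\cL(1+t)^{q'}\in1+s^{q'}F[\![s]\!]$.

There is an $\Fa$-automorphism $\sigma$ of $E$ with
\[
\sigma(\cL u_i)=\lambda^{b_i}\cL u_i=\cL\big((1+t)^{q'b_i}u_i\big)\qquad(1\le i\le r).
\]
Indeed, fix $J$ and $p^j>J$. The class $\bar b$ of $b$ modulo $p^j$ is zero or lies in $\Lambda$. On the field generated by the coefficients of order at most $J$, take the identity in the first case. In the second, take the map induced by the substitution $g_{\bar b}\mapsto\lambda g_{\bar b}$ in Proposition~\ref{prop:jets}. These automorphisms are compatible as $J$ grows, and they define $\sigma$.

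By the universal formulas for $\partial^l(\partial^ju/u)$, the automorphism $\sigma$ commutes with the homomorphism $\sum s^l\partial^l:E\to E[\![s]\!]$ on generators, hence on $E$. It fixes $u$, since $\lambda\equiv1\bmod s^{q'}$. Therefore it fixes $\cL u$. This means that
\[
\cL\big((1+t)^{q'\sum n_ib_i}\big)=1,
\]
so $\sum n_ib_i=0$. This holds for every cluster point $b$. By compactness of $\ZZ_p^r$, the exponents of $u$ tend to zero.

Now apply Proposition~\ref{prop:jets} to $u$ alone. For every $J$ the set $\Lambda$ is empty, so $\cL u\in\Fa[\![s]\!]$.
\end{proof}

Part (2) of Theorem~\ref{thm:FP} follows at once, because $\Fa\subset E$.

For part (1), take a shortest $\Fa$-linear relation $\sum_{i=1}^mc_iw_i=0$ among monomials $w_i$ in $u_1,\dots,u_r$ with distinct exponent vectors. Then $m\ge2$. Group the terms according to their classes modulo $E^\times$. By Lemma~\ref{lem:kolchin} with $M=E$, each group sums to zero. So there is only one group, and all $w_i/w_1$ lie in $E$. By Proposition~\ref{prop:E}, $\cL(w_i/w_1)\in\Fa[\![s]\!]$. Now Lemma~\ref{lem:kolchin} with $M=\Fa$ shows that $w_i/w_{i'}\in\Fa$ for some $i\ne i'$. This is the required algebraic monomial.\qed

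\end{document}
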